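\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}

\begin{document}

\title{On the spin-wave conjecture and the Markov property of conditioned loop-soups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the XY and $O(N)$ models on $\Z^d$, $d\ge 3$, which can be viewed as loop-soups conditioned to have a constant occupation time. We show that at {\em every} temperature at which the spontaneous magnetization is positive, the transverse correlation is asymptotic to a positive multiple of $\|x\|^{2-d}$, and that the transverse spin field converges to the Gaussian Free Field. The proof involves no small parameter. It combines the spatial Markov property, applied across coordinate and diagonal hyperplanes, with the Lee--Yang theorem. We also obtain the asymptotics of the two-point connectivity function of the loops.
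\end{abstract}

\maketitle

\section{Introduction}

Bloch, and later Dyson \cite{Dy}, described ordered ferromagnets in terms of small oscillations of the spins around a common direction. For classical spins $\sigma_x$ on the unit sphere of $\R^N$, $N\ge2$, this picture leads to the {\em spin-wave conjecture}: in dimension $d\ge3$, and throughout the ordered phase, the components of the spins that are orthogonal to the magnetization should behave at large distances like independent Gaussian Free Fields (GFF). Fr\"ohlich, Simon and Spencer \cite{FSS} proved that the ordered phase exists. Their infrared bound and Mermin's inequality \cite{Me} determine the transverse correlation in Fourier space, up to multiplicative constants.

To our knowledge, the more precise results all require a small parameter. There are low-temperature expansions \cite{BFLLS,GO}, a renormalization group analysis of the correlations at low temperature \cite{BO}, and a GFF limit for the XY model when the temperature tends to zero with the mesh \cite{NW}. For the Villain model, which is a variant of the XY model with an explicit Gaussian component, Dario and Wu \cite{DW} obtained the exact asymptotics of the two-point function at sufficiently low temperature, building on \cite{FS}.

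In this paper, we treat the nearest-neighbour $O(N)$ model for all $N\ge2$, all $d\ge3$, and all inverse temperatures $\beta$ at which the spontaneous magnetization $M$ is positive. In any state obtained by letting a magnetic field decrease to zero, we prove that there is a constant $A\in[M^2/\beta,1/\beta]$ for which the following holds:
\begin{itemize}
\item The correlation of each transverse component is asymptotic to $A$ times the Green's function of the Laplacian in $\R^d$. Moreover, $\la\sigma_0\cdot\sigma_x\ra-M^2$ is asymptotic to a positive multiple of $\|x\|^{2-d}$ (Theorem \ref{t1}).
\item The rescaled transverse field converges to $\sqrt A$ times a GFF with $N-1$ independent components (Theorem \ref{t2}).
\end{itemize}

The reflection positivity that we use is related to Werner's description \cite{W} of the spatial Markov property of loop-soups. When a soup is cut along a separating set, the two sides communicate only through the loose ends lying on that set, and it does not matter how these ends are connected on either side. This survives conditioning on the occupation times, which turns the soup into the $O(N)$ model. In terms of spins it becomes the usual Markov property, and when the separating set is a plane of symmetry, it gives the classical reflection positivity \cite{FILS}.

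The proof plays such cuts in different directions against each other. Comparing coordinate cuts with diagonal ones shows that the limiting covariance is isotropic, and a concavity property identifies it as the Green's function. The limiting field is then harmonic on average on one side of a cut, given what happens on the other side. We propagate this to the region between two cuts, and deduce Wick's formula. The other main input is the Lee--Yang theorem. For the XY model, we will see that it also follows from the uniform hooking of the ends. For general $N$, we rely on its recent proof in \cite{LY}.

Several steps have precedents. Diagonal reflections were used by Aizenman and Duminil-Copin \cite{ADC} to compare two-point functions at different scales. Qiu \cite{Q1,Q2} showed that coordinate and diagonal reflection positivity force rotational invariance, and we claim no novelty for that step, although we prove the version that we need. The principle that a field with a free two-point function is free is due, in the Wightman setting, to Jost and Schroer, Federbush and Johnson \cite{FJ}, and Pohlmeyer \cite{Po}. Section 4 gives a Euclidean version of it that uses only the symmetries of the lattice.

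\section{Background and definitions}

In this section, we recall the relation between spins and loops, and we construct the state that we will study. The parameters $d\ge3$, $N\ge2$ and $\beta>0$ are fixed. We write $\|x\|$ for the Euclidean norm, $|x|$ for the supremum norm, and $K$ for constants that may change from line to line. The Green's function of $-\Delta$ in $\R^d$ is $\Gamma(x)=c_d\|x\|^{2-d}$.

\subsection{Spins and conditioned loop-soups}\label{sloops}

For a finite graph $\Lambda$ and fields $H_x\in\mathbb{C}^N$, let
$$Z(H)=\int\exp\Big(\beta\sum_{\{x,y\}}\sigma_x\cdot\sigma_y+\sum_xH_x\cdot\sigma_x\Big)\prod_xd\sigma_x,$$
where the first sum is over edges and $d\sigma$ is the uniform probability measure on the unit sphere of $\R^N$. Let $\nn=(1,0,\ldots,0)$. When $H_x=h\nn$ for all $x$, with $h>0$, we denote the corresponding expectation by $\la\cdot\ra_{\Lambda,h}$. The {\em transverse field} is $\pi_x=(\sigma^2_x,\ldots,\sigma_x^N)$.

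Expand each factor $\exp(\beta\sigma_x^i\sigma_y^i)$, and represent its $n$-th term by $n$ labelled links of colour $i$ on the edge $\{x,y\}$, with weight $\beta^n/n!$. In the same way, the field $h$ produces links of colour $1$ that go to a cemetery point. At a site with $2k$ link-ends, we use
\begin{equation}\label{hook}
\int\sigma^{i_1}\cdots\sigma^{i_{2k}}\,d\sigma=\frac{\#\{\text{pairings of the $2k$ ends that respect the colours}\}}{N(N+2)\cdots(N+2k-2)}.
\end{equation}
Choosing a pairing at each site hooks the links into closed loops, and into open paths of colour $1$ that start and end at the cemetery. The normalized weights define a random collection of loops and paths, which we call the {\em conditioned soup}. It corresponds to $N$ independent soups of intensity $c=1$, conditioned to have a constant total occupation time (see \cite{BFS,BU}, and \cite[Section 4]{W} for the Ising and XY cases). As in \cite{W}, the hookings are uniform and independent given the coloured links.

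\subsection{The Lee--Yang property}

We will use the following statement:

\medbreak
\noindent (LY) {\em On any finite graph, with arbitrary non-negative couplings on the edges in place of $\beta$, one has $Z(H)\ne0$ whenever $\re H_x^1>\|\im(H_x^2,\ldots,H_x^N)\|$ for all $x$.}
\medbreak

In this form and for all $N\ge2$, this is \cite[Theorem 1.1]{LY}. The Lee--Yang theorems for $N=2,3$ are classical, see \cite{DN,LS}.

Let us explain how to read (LY) off the hooking when $N=2$. If one expands in the variables $\sigma^1\pm i\sigma^2$, the links become oriented, and the links to and from the cemetery get the weights $(H_x^1\pm iH_x^2)/2$, which have positive real parts. At a site with $k$ incoming and $k$ outgoing ends, each of the $k!$ hookings has weight $1/k!$. Since the Bessel function $J_0$ has real zeros, $\sum_ks^k/k!^2=\prod_j(1+\alpha_js)$ with $\alpha_j>0$. Hence $1/k!$ is the sum of $\alpha_{j_1}\cdots\alpha_{j_k}$ over all $k$-tuples of distinct indices: each visit to the site chooses its own slot $j$. Give each slot an entrance vertex and an exit vertex, joined by an edge of weight $1/\alpha_j$ that is occupied when the slot is unused. With finitely many slots, $Z(H)$ becomes a positive multiple of a monomer-dimer partition function whose monomer weights have positive real parts. This does not vanish by the Heilmann--Lieb theorem \cite{HL}, and Hurwitz's theorem allows us to pass to the limit. (A description of XY currents as a limit of dimers is also announced in \cite[Remark 1.1]{HLRU}.)

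We return to general $N$ and record two consequences of (LY). The first is that
\begin{equation}\label{pos}
\re\,\partial_{H_x^1}\log Z(H)\ge0\quad\text{in the domain of (LY).}
\end{equation}
Indeed, attach to $x$ a new vertex, with a small coupling $J$ and a field $\zeta\nn$. This multiplies $Z(H)$ by $F(\zeta)+JF'(\zeta)\partial_{H_x^1}\log Z+O(J^2)$, where $F(\zeta)=\int e^{\zeta\sigma^1}d\sigma$. The Bessel function $F$ has a simple zero $\zeta_0$ on the imaginary axis. This zero moves to $\zeta_0-J\partial_{H^1_x}\log Z+O(J^2)$, and by (LY) it cannot enter the right half-plane.

The second consequence, in the spirit of \cite{Ne}, concerns the fourth cumulant $\kappa_4$. Under $\la\cdot\ra_{\Lambda,h}$,
\begin{equation}\label{kurt}
\kappa_4\Big(\sum_xf_x\,\nu\cdot\pi_x\Big)\le0\qquad\text{for all $f\ge0$ and $\nu\in\R^{N-1}$.}
\end{equation}
By symmetry, it is enough to consider $X=\sum_xf_x\sigma_x^2$. Its characteristic function at $a$ is proportional to $Z(H)$ for $H_x=(h,iaf_x,0,\ldots,0)$. After a rotation by an angle $\vartheta\in(-\pi/2,\pi/2)$, which does not change $Z$, we have $\re H_x^1=h\cos\vartheta-f_x\im a\,\sin\vartheta$ and $|\im H^2_x|=f_x|\re a|\cos\vartheta$. If $a$ is not real, (LY) applies for $\vartheta$ close to one of $\pm\pi/2$. The characteristic function is even and of exponential type, so it is equal to $\prod_j(1-a^2/a_j^2)$ with real $a_j$. This gives $\kappa_4(X)=-12\sum_ja_j^{-4}$.

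\subsection{The ordered state}

The infrared bound is proved on tori, whereas diagonal cuts require domains such as cubes. We therefore need to know that both lead to the same state (see \cite{FR} for similar uses of the Lee--Yang theorem).

\begin{proposition}\label{pstate}
Let $h>0$. The measures $\la\cdot\ra_{\Lambda,h}$ have the same limit $\la\cdot\ra_h$ along all sequences of cubes that exhaust $\Z^d$, and along tori of increasing size. If $\la\sigma_0\ra_h=M_h\nn$, then for all finitely supported $f:\Z^d\to\R^N$,
\begin{equation}\label{gd}
\Big\la\exp\sum_xf_x\cdot(\sigma_x-M_h\nn)\Big\ra_h\le\exp\Big(\frac{(f,(-\Delta)^{-1}f)}{2\beta}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Fix a finite set $S$ and real fields $(g_x)_{x\in S}$ with $g_x^1\ge0$. In finite volume, the expectation of $\sigma_x^1$ in the field $h\nn+g$ is holomorphic in $\{\re h>0\}$, and has a non-negative real part by \eqref{pos}. When $h$ is real and large, changing one neighbour changes the conditional law of a spin by $O(h^{-1/2})$ in total variation. Dobrushin's criterion then shows that this expectation has a limit that does not depend on the sequence of graphs. By Vitali's theorem, the same is true for all $h>0$.

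Let now $\mathcal L$ and $\mathcal L'$ be the Laplace transforms of $(\sigma_x)_{x\in S}$ under two limit points, and write $g=(g^1,g^\perp)$. We have just shown that $\mathcal L/\mathcal L'$ does not depend on $g^1\ge0$. In particular, it is equal to $1$ when $g^\perp=0$. When all the $g_x^1$ tend to infinity, the tilted spins concentrate at $\nn$, so that $\mathcal L(g^1,g^\perp)/\mathcal L(g^1,0)\to1$, and similarly for $\mathcal L'$. Hence $\mathcal L=\mathcal L'$.

Gaussian domination on even tori \cite{FSS} gives \eqref{gd} when $f=-\Delta v$ for a finitely supported $v$. Away from the origin, the spectral measure of $\sigma-M_h\nn$ is therefore bounded by that of $(-\beta\Delta)^{-1}$. It has no atom at the origin. Indeed, the pressure depends only on the norm of the field and is analytic in $h>0$ by (LY). It is thus differentiable at $h\nn$, which implies that the spatial average of $\sigma$ is almost surely constant. Finally, since $d\ge3$, every $f$ is a limit of functions $-\Delta v$ for the norm that appears in \eqref{gd}, and we conclude with Fatou's lemma.
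\end{proof}

The spontaneous magnetization is $M=\lim_{h\downarrow0}M_h$. {\em From now on, we assume that $M>0$, and $\la\cdot\ra$ denotes any limit point of $\la\cdot\ra_h$ as $h\downarrow0$.} This is a Gibbs state without field. It is invariant under all symmetries of $\Z^d$ and all orthogonal transformations of $\pi$. It satisfies \eqref{kurt}, and \eqref{gd} with $M$ in place of $M_h$.

Let us also recall Mermin's inequality \cite{Me}. Let $\delta=\sigma^1\partial_{\sigma^2}-\sigma^2\partial_{\sigma^1}$, and let $\psi$ be a real polynomial on the sphere. Then, for finitely supported real $f$,
\begin{equation}\label{mermin}
\Var\Big(\sum_xf_x\psi(\sigma_x)\Big)\ge\frac{\la\delta\psi(\sigma_0)\ra^2}{\beta}\,(f,(-\Delta)^{-1}f).
\end{equation}
To see this, let $D=\sum_xv_x\delta_x$, where $v$ is finitely supported and $\delta_x$ acts on $\sigma_x$, and let $V=\beta D\sum\sigma_x\cdot\sigma_y$. Integration by parts gives $\la DF\ra=-\la FV\ra$. Thus $\la V\ra=0$ and $\la V^2\ra=-\la DV\ra\le\beta(v,-\Delta v)$. It remains to take $F=\sum_xf_x\psi(\sigma_x)$, apply the Cauchy--Schwarz inequality and optimize over $v$.

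\subsection{Mirrors}\label{smirror}

Let $\U$ be the set of vectors $\pm e_i$ and $\pm e_i\pm e_j$ with $i\ne j$. A {\em mirror} is a hyperplane $\{x\cdot u=k\|u\|^2/2\}$ with $u\in\U$ and $k\in\Z$. The reflection $\theta$ in a mirror preserves $\Z^d$.

Suppose that the mirror contains sites. These sites separate a cube centred on the mirror into two symmetric parts. By \eqref{hook}, the two sides of the conditioned soup interact only through the numbers $a$ and $b$ of ends of each colour that they leave at each site of the mirror. The weight of all ways of joining them is the integral of the monomial $\sigma^{a+b}$ against the spin weight of the mirror, and this is a positive semi-definite matrix in $(a,b)$. Equivalently, given the spins on the mirror, the two sides are independent and each has the law of the reflection of the other. Using Proposition \ref{pstate}, we get
$$(F,F)\ge0,\qquad\text{where }(F,F')=\la\,\overline{\theta F}\,F'\,\ra,$$
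for functions $F$ of the spins in one closed half-space. The remaining mirrors bisect edges, and for them the same inequality is proved in \cite{FSS,FILS}.

Each mirror therefore defines a Hilbert space, on which the translation by $u$ acts as a self-adjoint contraction $T$ (see \cite{GJ} for this standard construction). We also have $T\ge0$, because $(F,TF)$ is the form associated with the next parallel mirror.

\section{The two-point function}

Let $\psi$ be a real polynomial on the sphere, and let $C(x)=\Cov(\psi(\sigma_0),\psi(\sigma_x))$.

\begin{Theorem}\label{t1}
Suppose that the variance of $\sum_{|x|\le r}\psi(\sigma_x)$ is $O(r^{d+2})$. Then there is a constant $A_\psi\ge\la\delta\psi(\sigma_0)\ra^2/\beta$ such that $C(x)=(A_\psi+o(1))\,\Gamma(x)$ as $x\to\infty$.

In particular, there are $A\in[M^2/\beta,1/\beta]$ and $A'\in[0,1/\beta]$ such that for $2\le i\le N$,
$$\la\sigma_0^i\sigma_x^i\ra\sim A\,\Gamma(x)\qquad\text{and}\qquad\la\sigma_0\cdot\sigma_x\ra-M^2\sim\big((N-1)A+A'\big)\,\Gamma(x).$$
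\end{Theorem}

The second part is the first one applied to the coordinates of $\sigma$, for which the assumption holds by \eqref{gd}. Once the asymptotics are known, the bounds on the constants follow from \eqref{gd} and \eqref{mermin}, with $f$ the indicator function of a large cube. So we only have to prove that $C(x)/\Gamma(x)$ converges.

\subsection{Estimates on the lattice}

We first turn the assumption on the variance into pointwise bounds.

\begin{lemma}\label{lreg}
For $k=0,1,2$, the differences of order $k$ of $C$ in any coordinate direction are bounded by $K(1+|x|)^{2-d-k}$.
\end{lemma}

\begin{proof}
Let $a(r)=\sup_{|x|\ge r}|C(x)|$. Take $u\in\U$ and $x$ with $s=x\cdot u\ge8$. Consider the mirror $\{y\cdot u=\lfloor s/2\rfloor\}$, and let $m=\lfloor s/8\rfloor$. Let $F$ and $F'$ be the centred versions of $\psi(\sigma_{\theta0})$ and $\psi(\sigma_{x-mu})$. Then $C(x+ju)=(F,T^{m+j}F')$ for $j\ge0$, and both $(F,F)$ and $(F',F')$ are at most $a(s/4)$. Since $0\le T\le1$, the norm of $T^m(1-T)^k$ is at most $Km^{-k}$. Writing $\nabla_uC(x)=C(x+u)-C(x)$, we get
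\begin{equation}\label{diff}
|\nabla_u^kC(x)|\le Ks^{-k}a(s/4)\qquad\text{for }k=1,2.
\end{equation}
Suppose that $|x|$ is large and that, say, $x_1=|x|$. For each $j\ne1$, both $u=e_1$ and one of $u=e_1\pm e_j$ satisfy $x\cdot u\ge|x|$. Hence all first differences of $C$ at $x$ are bounded by $Ka(|x|/8)/|x|$.

Let $\varepsilon\le1/4$, and average $C(x+y-y')$ over $|y|,|y'|\le\varepsilon|x|$. By the assumption and the Cauchy--Schwarz inequality, this average is at most $K(\varepsilon|x|)^{2-d}$ in absolute value. It differs from $C(x)$ by at most $K\varepsilon a(|x|/16)$. For large $r$, we therefore have
$$a(r)\le K(\varepsilon r)^{2-d}+K\varepsilon\,a(r/16).$$
Choosing $\varepsilon$ such that $K\varepsilon16^{d-2}\le1/2$, we get $a(r)=O(r^{2-d})$ by induction. This settles $k=0$ and $k=1$.

Consider now the second difference in the direction $e_1$. If $|x_1|\ge|x|/2$, we use \eqref{diff} directly. Otherwise, we may assume that $x_2=|x|$. Add the centred second differences at $x$ in the directions $e_2+e_1$ and $e_2-e_1$, and subtract those at $x+e_1$ and $x-e_1$ in the direction $e_2$. The result is twice the centred second difference at $x$ in the direction $e_1$, and \eqref{diff} applies to each of the four terms.
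\end{proof}

Write $x=(t,y)$ with $y\in\Z^{d-1}$. Since $C$ is even in $t$, the lemma gives $|C(0,y)-C(t,y)|\le Kt^2(1+|y|)^{-d}$. For integers $t\ge0$, we can therefore define
$$R(t)=\sum_{y\in\Z^{d-1}}\big(C(0,y)-C(t,y)\big).$$
Let $F_r$ be the sum of the centred variables $\psi(\sigma_{(0,y)})$ over $|y|\le r$, divided by $(2r+1)^{(d-1)/2}$. For the mirror $\{x_1=0\}$, dominated convergence gives $R(t)=\lim_{r\to\infty}(F_r,(1-T^t)F_r)$. Thus $R$ is non-negative and concave, and $R(t)/t$ has a finite limit, which we call $A_\psi/2$.

By Lemma \ref{lreg} and the Arzel\`a--Ascoli theorem, the functions $L^{d-2}C(\lfloor Lx\rfloor)$ converge along subsequences as $L\to\infty$, locally uniformly in $\R^d\setminus\{0\}$ and in $L^1_{\rm loc}(\R^d)$. Let $c$ be such a limit. It has the symmetries of the cube, $|c(x)|\le K\|x\|^{2-d}$, and $|\nabla c(x)|\le K\|x\|^{1-d}$ almost everywhere. Dominated convergence in $R(\lfloor Lt\rfloor)/L$ gives
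\begin{equation}\label{radon}
\int_{\R^{d-1}}\big(c(0,y)-c(t,y)\big)\,dy=A_\psi\,t/2\qquad\text{for all }t>0.
\end{equation}
Note that $A_\psi$ does not depend on the subsequence. Our goal is now to show that $c=A_\psi\Gamma$.

\subsection{Comparing coordinate and diagonal cuts}

Consider a random field $\Phi$ on $\R^d$, possibly vector-valued, that is indexed linearly by smooth compactly supported test functions and is continuous in probability. We say that a random variable {\em lives in} an open set if it is a function of the $\Phi(f)$ for $f$ supported in some fixed compact subset of it. We call $\Phi$ a {\em mirror field} if its law is invariant under the translations $\tau_x$ and under the reflections $\theta$ with normal in $\U$, and if $E[\overline{\theta F}F]\ge0$ whenever $F\in L^2$ lives on one side of the plane of $\theta$.

As on the lattice, each such plane defines a Hilbert space, whose norm is bounded by the $L^2$ norm, and on which the normal translations form a self-adjoint contraction semigroup. In particular, if $F$ and $F'$ live respectively in $\{x\cdot u<b\}$ and $\{x\cdot u>b\}$, then
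\begin{equation}\label{hol}
s\mapsto E[F\,\tau_{su}F']\ \text{ extends holomorphically to }\{\re s>0\},\text{ and is bounded by }\|F\|_2\|F'\|_2.
\end{equation}
For the plane $\{x_1=0\}$, we write $e^{-t\mathcal H}$ for this semigroup, and $e^{iyP_j}$ for the unitary group of translations in the direction $e_j$, $j\ge2$. These operators commute.

\begin{proposition}\label{pspec}
For any mirror field, $|P_j|\le\mathcal H$ for all $j\ge2$.
\end{proposition}

In other words, a variable that is moved away from the cut becomes analytic with respect to translations along the cut. We will use this here and again in Section 4.

\begin{proof}
We take $j=2$. Let $F\in L^2$ live in $(0,r)\times(-r,r)^{d-1}$, and let $m$ be its spectral measure for $(\mathcal H,P_2)$. For $s,t>0$, define
$$\varphi(s,t)=E\big[\overline{\theta F}\;\tau_{4re_1+s(e_1+e_2)+t(e_1-e_2)}F\big]=\int e^{-(4r+s+t)\lambda+i(s-t)p}\,m(d\lambda,dp).$$
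The two variables in this expectation are separated by each of the planes $\{x_1\pm x_2=2r\}$. By \eqref{hol}, the function $\varphi(e^z,e^w)$ extends holomorphically to $|\im z|<\pi/2$ for real $w$, and to $|\im w|<\pi/2$ for real $z$, with a uniform bound.

It follows that it extends to $\{|\im z|+|\im w|<\pi/2\}$, and that it is bounded on $\{|\im z|+|\im w|\le\alpha\}$ for each $\alpha<\pi/2$. This is the flat tube theorem, and the proof is short. Multiply by $e^{-(z-z_0)^2-(w-w_0)^2}$ with $z_0,w_0$ real, and shift either contour of integration. The Fourier transform is then $O(e^{-\alpha'\max(|\xi|,|\eta|)})$ for each $\alpha'<\pi/2$, uniformly in $(z_0,w_0)$, and Fourier inversion gives the extension.

Fix $\ell>0$. On $(-\ell,\ell)$, the function $y\mapsto\varphi((\ell+y)/2,(\ell-y)/2)$ is the Fourier transform of a finite positive measure. We have just seen that it continues analytically along the imaginary segment between $-i\ell$ and $i\ell$. In this situation, the Laplace integral converges on the segment and is equal to the continuation \cite[Chapter 7]{Lu}. Hence, for each $b\in(-1,1)$,
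$$\sup_{\ell>0}\int e^{-4r\lambda}\,e^{-\ell(\lambda-bp)}\,m(d\lambda,dp)<\infty.$$
Letting $\ell\to\infty$ shows that $m$ is supported in $\{|p|\le\lambda\}$. This concludes the proof, because the variables $F$ are dense.
\end{proof}

\subsection{Identification of the limit}

Let us now finish the proof of Theorem \ref{t1}.

\begin{proof}
The limit $c$ is a covariance that is reflection positive for all normals in $\U$, so the centred Gaussian field with covariance $c$ is a mirror field. Since $c$ is continuous away from the origin, the field at a point of $\{x_1>0\}$ defines a vector in the Hilbert space. By the spectral theorem and Proposition \ref{pspec},
$$c(t,y)=\int e^{-t\lambda+ip\cdot y}\,m(d\lambda,dp)\qquad\text{for }t>0,$$
where $m$ is a positive measure on $\{|p|\le\lambda\}$.

Let $\chi$ be a real test function on $\R^{d-2}$, and set $k(x_1,x_2)=\iint c(x_1,x_2,z-z')\chi(z)\chi(z')\,dz\,dz'$. The function $k$ has a representation of the same type, with $p\in\R$. The bound on $c$ gives $k(t,0)\le K(1+\log_+(1/t))$. Fix $r>0$, and let $\gamma(\vartheta)=k(r\cos\vartheta,r\sin\vartheta)$. If $\vartheta=a+ib$ with $|a|<\pi/2$, and if $|p|\le\lambda$, then
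$$\re(\lambda\cos\vartheta-ip\sin\vartheta)=\cos a\,(\lambda\cosh b+p\sinh b)\ge\lambda e^{-|b|}\cos a.$$
So $\gamma$ is holomorphic in the strip $|a|<\pi/2$, and for $|a|\le\pi/4$,
$$|\gamma(a+ib)|\le k(re^{-|b|}\cos a,0)\le K(1+|b|).$$
By the symmetries of the cube, $\gamma$ has period $\pi/2$. It therefore extends to a periodic entire function of at most linear growth, which has to be constant. Polarizing in $\chi$ (recall that $c$ is even in $z$), we see that $c$ is invariant under the rotations of the first two coordinates. The same holds for any two coordinates, so $c$ is radial.

The function $A_\psi\Gamma$ also satisfies \eqref{radon}. Write $c(x)-A_\psi\Gamma(x)=q(\|x\|^2)$, so that $q(s)\to0$ at infinity and $|q'(s)|\le Ks^{-d/2}$. Differentiating \eqref{radon} and using polar coordinates gives
$$\int_0^\infty q'(s+w)\,w^{(d-3)/2}\,dw=0\qquad\text{for almost all }s>0.$$
This is Abel's equation. If $d$ is odd, differentiating it $(d-3)/2$ times gives $\int_s^\infty q'=0$. If $d$ is even, differentiating it $(d-2)/2$ times replaces the kernel by $w^{-1/2}$, and one more integration against $w^{-1/2}$ gives the same conclusion. Hence $q=0$.

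All subsequential limits are thus equal to $A_\psi\Gamma$. Since the convergence is uniform on the unit sphere, $C(x)/\Gamma(x)\to A_\psi$.
\end{proof}

\section{Convergence to the Gaussian Free Field}

For a test function $f$ on $\R^d$, define the random vector
$$\Phi_L(f)=L^{-(d+2)/2}\sum_{x\in\Z^d}f(x/L)\,\pi_x\in\R^{N-1}.$$
We write $\Gamma(f,g)=\iint f(x)\Gamma(x-y)g(y)\,dx\,dy$ and $\|f\|_{-1}^2=\Gamma(\bar f,f)$.

\begin{Theorem}\label{t2}
As $L\to\infty$, the field $\Phi_L$ converges to the centred Gaussian field with covariance
$$E[\Phi^a(f)\Phi^b(g)]=A\,1_{\{a=b\}}\,\Gamma(f,g),$$
where $A>0$ is the constant of Theorem \ref{t1}. The convergence holds for all finite-dimensional distributions and all joint moments.
\end{Theorem}

By \eqref{gd}, every sequence of values of $L$ has a subsequence along which the finite-dimensional distributions and the moments converge. Let $\Phi$ be such a limit. It is a mirror field, it has the above covariance by Theorem \ref{t1}, and
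\begin{equation}\label{sub}
E\exp(\Phi^a(f))\le\exp\big(\|f\|^2_{-1}/(2\beta)\big).
\end{equation}
In particular, each $L^p$ norm of $\Phi^a(f)$ is bounded by a multiple of $\|f\|_{-1}$, so that $\Phi(f)$ is defined by continuity for all bounded $f$ with compact support. We have to show that $\Phi$ is Gaussian.

\subsection{The variance is not random}

Nothing in the Markov property prevents $\Phi$ from being a GFF multiplied by a random constant. This is ruled out by \eqref{kurt}.

\begin{lemma}\label{lerg}
For all test functions $f$ and all $a,b$, the averages $r^{-1}\int_0^r\tau_{ye_2}\big(\Phi^a(f)\Phi^b(f)\big)dy$ converge in $L^2$ to $E[\Phi^a(f)\Phi^b(f)]$ as $r\to\infty$.
\end{lemma}

\begin{proof}
By polarization, first in the components and then in $f$, it is enough to study the averages of $X_y^2$, where $X_y=\tau_{ye_2}(\nu\cdot\Phi(f))$ and $f\ge0$. By the mean ergodic theorem, they converge in $L^2$ to some variable $Y$. The spectral theorem for the semigroup in the direction $e_2$ shows that $\Cov(X_0^2,X_y^2)$ has a limit as $y\to\infty$, and this limit must be $\Var Y$.

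Fix $n$, expand the fourth cumulant of $X_r+X_{2r}+\cdots+X_{nr}$ by multilinearity, and let $r\to\infty$. Consider a term in which the largest or the smallest index appears only once. The corresponding variable is separated from the other three by a plane at distance of order $r$ from it. Its norm in the Hilbert space of that plane tends to zero, because $\Gamma$ vanishes at infinity. By the Cauchy--Schwarz inequality, such a term tends to zero. In the other terms, the indices are all equal or form two pairs. By \eqref{kurt},
$$n\,\kappa_4(X_0)+3n(n-1)\Var Y\le0.$$
Since $n$ is arbitrary, $\Var Y=0$.
\end{proof}

\subsection{Harmonicity between two cuts}

Suppose that $f$ is supported on one side of a coordinate plane. In the Hilbert space of this plane, the squared norm of $\Phi^a(\Delta f)$ is $A\int\nabla(\theta f)\cdot\nabla f=0$. Hence
\begin{equation}\label{one}
E[\Phi^a(\Delta f)\,B]=0\quad\text{if $B\in L^2$ lives on the other side of the plane.}
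\end{equation}
We now extend this to variables that surround $f$. A {\em slab} is a set $\Sigma=\{s<x_1<t\}$. A variable $B$ is {\em exterior} to $\Sigma$ if $B=B_-B_+$, where $B_-$ and $B_+$ have moments of all orders and live in $\{x_1<s\}$ and $\{x_1>t\}$ respectively.

\begin{lemma}\label{lslab}
Let $f$ be supported in a slab $\Sigma$, and let $B$ be exterior to $\Sigma$. Let $Y$ be either a constant, or a variable with moments of all orders that lives in $\Sigma$ and is separated from the support of $f$ by a plane $\{x_j=b\}$ with $j\ge2$. Then $E[\Phi^a(\Delta f)\,Y\,B]=0$.
\end{lemma}

\begin{proof}
By truncation, we can assume that $Y$, $B_-$ and $B_+$ are real and bounded by $1$. We can also assume that $\Sigma=\{0<x_1<\ell\}$. Let $X=\Phi^a(\Delta f)Y$, and consider the map $\hat X:F\mapsto X\,\tau_{\ell e_1}F$ on variables with moments of all orders that live in $\{x_1>0\}$.

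Let us check that $\hat X$ is bounded on the Hilbert space of $\{x_1=0\}$, using multiple reflections as in \cite{GJ}. Its adjoint is the map associated with the reflection of $X$ in $\{x_1=\ell/2\}$. Set $S=\hat X^*\hat X$. For bounded $F$ and $n$ a power of $2$, repeated use of the Cauchy--Schwarz inequality gives
$$(F,SF)\le(F,F)^{1-1/n}\,(F,S^nF)^{1/n}.$$
The variable $S^nF$ involves $2n$ reflected copies $f_1,\ldots,f_{2n}$ of $f$, which have disjoint supports. Using $|z|\le e^z+e^{-z}$ and \eqref{sub}, we get
$$(F,S^nF)\le\|F\|_\infty^2\,E\prod_{k\le2n}|\Phi^a(\Delta f_k)|\le\|F\|_\infty^2\,4^n\exp\big(n\|\nabla f\|_2^2/\beta\big).$$
Letting $n\to\infty$ shows that $\hat X$ is bounded.

The variables $B_\pm$ live at distance more than some $\varepsilon>0$ from $\Sigma$. There are therefore vectors $F_\pm$ such that, for all real $y$ (and with $j=2$ if $Y$ is constant),
$$E[\tau_{ye_j}(X)\,B]=\big(e^{-\varepsilon\mathcal H-iyP_j}F_-,\ \hat X\,e^{-\varepsilon\mathcal H-iyP_j}F_+\big).$$
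By Proposition \ref{pspec}, this is a real-analytic function of $y$. Recall that $B$ lives in a bounded set. When $y$ is large and has the appropriate sign, a plane orthogonal to $e_j$ separates the translate of $f$ from both $B$ and the translate of $Y$. The function then vanishes by \eqref{one}. So it vanishes identically, and in particular at $y=0$.
\end{proof}

It remains to understand what happens when $f$ overlaps another insertion of the field.

\begin{proposition}\label{pcontact}
If $f$ and $g$ are supported in a slab $\Sigma$, and if $B$ is exterior to $\Sigma$, then
$$E[\Phi^a(-\Delta f)\,\Phi^b(g)\,B]=A\,1_{\{a=b\}}\,E[B]\int fg.$$
\end{proposition}

Note that the exterior enters only through $E[B]$. This is what one expects if, given the exterior, the field in the slab is a harmonic function plus an independent GFF.

\begin{proof}
Call $W(f,g)$ the left-hand side, extended bilinearly to complex test functions. By H\"older's inequality and \eqref{sub},
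\begin{equation}\label{bil}
|W(f,g)|\le K\|\nabla f\|_2\,\|g\|_{-1}.
\end{equation}
We first claim that $W(f,g)=0$ when the supports are disjoint. Using partitions of unity, we can assume that they are separated by a plane orthogonal to some $e_j$. If $j\ge2$, we apply Lemma \ref{lslab} with $Y=\Phi^b(g)$. If $j=1$, we apply it with $Y=1$ in a thinner slab, and include $\Phi^b(g)$ in $B_-$ or $B_+$.

The distribution kernel of $W$ is thus supported on the diagonal. Locally, it can be written as a finite sum $W(f,g)=\sum_\alpha w_\alpha(g\,\partial^\alpha f)$, where the $w_\alpha$ are distributions. The function $\xi\mapsto W(e^{i\xi\cdot x}f,e^{-i\xi\cdot x}g)$ is then a polynomial. It is bounded, because the two norms in \eqref{bil} are $O(\|\xi\|)$ and $O(1/\|\xi\|)$ respectively. Looking at the terms of highest degree, we find that $w_\alpha=0$ for all $\alpha\ne0$. Hence $W(f,g)=w(fg)$ for a distribution $w$ on $\Sigma$.

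Let $w'$ be the distribution obtained by exchanging $a$ and $b$. Computing $E[\Phi^a(\Delta f)\Phi^b(\Delta g)B]$ in two ways gives $w(f\Delta g)=w'(g\Delta f)$. Take $f=e^{i\xi\cdot x}\chi$, and take $g$ equal to $e^{-i\xi\cdot x}$ near the support of $\chi$. We get
$$-\|\xi\|^2w(\chi)=w'\big(-\|\xi\|^2\chi+2i\xi\cdot\nabla\chi+\Delta\chi\big)\qquad\text{for all }\xi.$$
It follows that $w=w'$ and $\nabla w=0$. So $w$ is a constant.

To identify this constant, take $f$ real and $g=-\Delta f$. Since $\Sigma$ is invariant under translations in the direction $e_2$,
$$w\,\|\nabla f\|_2^2=E\big[\tau_{ye_2}\big(\Phi^a(\Delta f)\Phi^b(\Delta f)\big)\,B\big]\qquad\text{for all }y.$$
Averaging over $y$ and using Lemma \ref{lerg}, we obtain $w=A\,1_{\{a=b\}}E[B]$.
\end{proof}

\subsection{Wick's formula}

Let us now conclude the proof of Theorem \ref{t2}.

\begin{proof}
We claim that for all test functions $f,g_1,\ldots,g_n$,
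\begin{equation}\label{sd}
E\Big[\Phi^a(-\Delta f)\prod_{i\le n}\Phi^{b_i}(g_i)\Big]=A\sum_{i\le n}1_{\{a=b_i\}}\Big(\int fg_i\Big)\,E\Big[\prod_{k\ne i}\Phi^{b_k}(g_k)\Big].
\end{equation}
Suppose first that the $g_i$ are supported in disjoint slabs. We can cover the support of $f$ by overlapping slabs $\Sigma_1,\ldots,\Sigma_n$, where $\Sigma_i$ contains the support of $g_i$ and is at positive distance from the other supports. Write $f=\sum_if_i$ with $f_i$ supported in $\Sigma_i$. Then $f_i=f$ on the support of $g_i$, and \eqref{sd} follows by applying Proposition \ref{pcontact} in each $\Sigma_i$.

In general, cut each $g_i$ into its restrictions to the slabs $\{k\varepsilon<x_1<(k+1)\varepsilon\}$, $k\in\Z$. There are $O(1/\varepsilon)$ pieces. Each of them has $L^1$ norm $O(\varepsilon)$, and also $\|\cdot\|_{-1}$ norm $O(\varepsilon)$, because $\Gamma$ is locally integrable on hyperplanes. Expand both sides of \eqref{sd} by multilinearity. When the $n$ pieces lie in different slabs, the two sides agree, by the first case and smooth approximation. There are $O(\varepsilon^{1-n})$ other terms, and each of them is $O(\varepsilon^n)$ on both sides. Letting $\varepsilon\to0$ proves \eqref{sd}.

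Finally, $\int fg_i=\Gamma(-\Delta f,g_i)$, and the functions $-\Delta f$ are dense for the norm $\|\cdot\|_{-1}$. So \eqref{sd} is the recursion that characterizes the moments of the Gaussian field in the statement. These moments determine the law, and all subsequential limits therefore coincide.
\end{proof}

\section{Consequences for the loops}

We end by translating these results back to the conditioned soup of Subsection \ref{sloops}. Long loops in the ordered phase of such models are expected to look Brownian (see for instance \cite{NCSOS}). In particular, the chance that two distant points lie on the same trajectory should decay like the Green's function.

For a loop or open path $\gamma$ of the soup, let $n_x(\gamma)$ be its number of visits to $x$. Let $n_x=\sum_\gamma n_x(\gamma)$ and $\ell_x(\gamma)=n_x(\gamma)/(N+2n_x)$. For $x\ne y$, we define the connectivity function
$$\mathcal K_{\Lambda,h}(x,y)=E\Big[\sum_{\gamma\text{ open}}\ell_x(\gamma)\ell_y(\gamma)+\frac2N\sum_{\gamma\text{ closed}}\ell_x(\gamma)\ell_y(\gamma)\Big].$$
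For the XY model, open and closed trajectories have the same weight.

\begin{proposition}
Let $\Lambda\uparrow\Z^d$, and then $h\downarrow0$ along the sequence that defines $\la\cdot\ra$. Then $\mathcal K_{\Lambda,h}(0,x)$ converges, and its limit is asymptotic to a positive multiple of $\Gamma(x)$ as $x\to\infty$.
\end{proposition}

\begin{proof}
Let $\psi=\sigma^1\sigma^2$. Inserting $\psi(\sigma_x)\psi(\sigma_y)$ in the expansion creates two extra ends at $x$ and two at $y$, of colours $1$ and $2$. At each of these two sites, remove the extra ends and hook their partners to each other. By \eqref{hook}, the old weight is the new one divided by $(N+2n_x)(N+2n_y)$. We obtain a trajectory with marked visits to $x$ and $y$, whose part between these visits has colour $2$. An open path has one such colouring. A closed loop has two, instead of its usual $N$ colourings. Hence $\mathcal K_{\Lambda,h}(x,y)=\la\psi(\sigma_x)\psi(\sigma_y)\ra_{\Lambda,h}$.

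Given the absolute values of all coordinates, their signs are independent ferromagnetic Ising models. This gives $0\le\la\psi(\sigma_x)\psi(\sigma_y)\ra\le\la\sigma_x^2\sigma_y^2\ra$. Since $\la\psi(\sigma_0)\ra=0$, Theorem \ref{t1} applies, and it remains to check that $\la\delta\psi(\sigma_0)\ra>0$.

We have $\delta\psi=2\sigma^+\sigma^-$, where $\sigma^\pm=(\sigma^1\pm\sigma^2)/\sqrt2$. By Theorem \ref{t1}, $\la\sigma_0^+\sigma_y^-\ra\to M^2/2$ as $y\to\infty$. We fix $y$ such that this correlation is at least $M^2/4$ in the finite-volume measures that approximate $\la\cdot\ra$. Condition on $|\sigma^+|$, $|\sigma^-|$ and the other coordinates. The signs of $\sigma^+$ and $\sigma^-$ are then independent Ising models in non-negative fields, with magnetizations $m^+$ and $m^-$. Fix a simple path from $0$ to $y$, and let $\xi$ be the product of $|\sigma_0^-|$ and of the factors $\tanh(\beta|\sigma_u^-||\sigma_v^-|)$ over its edges $\{u,v\}$. Griffiths' inequalities give $|\sigma_0^-|m_0^-\ge\xi\,|\sigma_y^-|m_y^-$. Therefore
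$$\la\sigma_0^+\sigma_0^-\ra_{\Lambda,h}\ge\la\xi V\ra_{\Lambda,h},\qquad\text{where }V=|\sigma_0^+|m_0^+\,|\sigma_y^-|m_y^-\in[0,1].$$
The mean of $V$ is at least $M^2/4$. The spins on the path have a joint density that is bounded uniformly in $\Lambda$ and $h\le1$. So there is a fixed $\varepsilon>0$ for which the probability that $\xi<\varepsilon$ is at most $M^2/8$. It follows that $\la\sigma_0^+\sigma_0^-\ra\ge\varepsilon M^2/8$.
\end{proof}

Theorem \ref{t2} also has an interpretation of this kind. For $n\le N-1$, inserting $n$ pairs of ends with different transverse colours gives the weight of the configurations with $n$ additional paths that join prescribed pairs of points. After rescaling and smearing the endpoints, this weight converges to $A^n$ times the product of the $n$ Green's functions. So, at large distances, the possible pairings have the same relative weights as in the unordered bridge measure of \cite{W}, although the conditioned paths interact.

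\medbreak
\noindent
{\bf Note.}
Our argument gives no rate of convergence. One also expects that the longitudinal constant $A'$ is zero, and that $A$ is equal to $M^2$ divided by the helicity modulus. We have not proved these two identifications.

\end{document}
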